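\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\St}{\mathrm{St}}
\newcommand{\statement}[2]{\par\medskip\textsc{#1.} {\em #2}\par\medskip}

\begin{document}

\title{Briot--Bouquet equations in several variables and single-valued inversion of Abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all non-degenerate meromorphic solutions of Briot--Bouquet systems in $n$ variables, and describe the systems of $n$ Abelian integrals which have a single-valued inverse. We also prove that trajectories of integrable algebraic systems have no natural boundaries, and that the meromorphic ones satisfy Hayman's growth conjecture.
\end{abstract}

\section{Introduction}

Briot and Bouquet \cite{BB} showed that a meromorphic function in $\C$ which solves a polynomial equation $P(y',y)=0$ lies in the class $W$: it is elliptic, or rational, or a rational function of $e^{az}$. Such a solution inverts an Abelian integral, so their theorem tells which Abelian integrals have a meromorphic inverse.

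One generalization is obtained by raising the order of the derivative. It was treated by Picard \cite{Pi1}, Eremenko \cite{E}, and Eremenko, Liao and Ng \cite{ELN}, and has recently been completed in \cite{ENZ} and \cite{M}.

\statement{Theorem A}{If $y$ is meromorphic in $\C$, and $y$ and $y^{(k)}$ are algebraically dependent, then $y\in W$ or $y^{(k)}=ay+b$.}

Here we raise the number of variables. Let $y_1,\dots,y_n$ be meromorphic in $\C^n$ and satisfy
\begin{equation}\label{BB}
P_{ij}\left(\partial y_i/\partial z_j,\,y_1,\dots,y_n\right)=0,\qquad 1\le i,j\le n,
\end{equation}
with non-zero polynomials $P_{ij}$. The obvious solutions are the Abelian functions, possibly degenerate. By these we mean the functions $R\circ\exp$, where $R$ is rational on a connected commutative algebraic group. For $n\ge2$ there are other solutions, for instance
$$y_1=e^{z_1},\qquad y_2=\wp(z_2+e^{z_1}).$$
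There are also single-valued solutions which are not meromorphic, such as $y_1=z_1$, $y_2=\wp(z_2+1/z_1)$.

The inversion problem for $n=2$ goes back to Picard \cite{Pi2} and Painlev\'e \cite{Pa}. Abe \cite{Abe} considered (\ref{BB}) for every $n$, in connection with algebraic addition theorems. The closest general results known to us are those of Guillot and Rebelo \cite{GR} and Guillot \cite{G}: a rational vector field with single-valued solutions on a surface is birationally holomorphic or preserves a fibration. Their methods are two-dimensional, and in dimension three Halphen's equations have single-valued solutions with natural boundaries.

To describe the answer for all $n$, let $H$ be a connected commutative algebraic group with Lie algebra $\mathfrak h=\C^n$. We call a regular map $\phi:H\to\C^n$ {\em triangular} if there are connected algebraic subgroups
$$H=H_0\supset H_1\supset\dots\supset H_m=0$$
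such that $\phi$ modulo $\mathfrak h_j$ is $H_{j-1}$-invariant for $1\le j\le m$. The equation
\begin{equation}\label{F}
F(z)=\exp\bigl(z+\phi(F(z))\bigr)
\end{equation}
then gives $F$ explicitly, first modulo $H_1$, then modulo $H_2$, and so on. Thus it defines a holomorphic map $F:\C^n\to H$.

\statement{Theorem 1}{Meromorphic functions $y_1,\dots,y_n$ in $\C^n$, whose Jacobian is not identically zero, satisfy a system $(\ref{BB})$ if and only if $y_i=R_i\circ F$, where the $R_i$ are rational functions on some $H$, and $F$ is given by $(\ref{F})$ with a triangular $\phi$.}

For $n=1$ the map $\phi$ is constant, and we recover the class $W$.

We now drop the assumption of meromorphy. A {\em system} $(X,\omega)$ will mean an irreducible complex algebraic variety $X$ of dimension $n$, with closed rational $1$-forms $\omega=(\omega_1,\dots,\omega_n)$ such that $\omega_1\wedge\dots\wedge\omega_n\not\equiv0$. By $X^0$ we denote any non-empty smooth Zariski open set where these forms are regular and pointwise independent. The system is {\em uniform} if, for some $X^0$, every path in $X^0$ with $\int\omega=0$ is closed. This says that the inverse of the Abelian integrals $z=\int\omega$ is single-valued. Nothing is assumed about its domain.

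\statement{Theorem 2}{Let $(X,\omega)$ be uniform, $n\ge1$. After a birational change of $X$ and a linear change of $\omega$, the variety $X$ is a principal bundle $X\to X'$ with a connected commutative algebraic group $B$ of positive dimension, and $\omega=(\omega',\omega'')$. Here $\omega'$ is the pull-back of a uniform system on $X'$, while $\omega''$ is $B$-invariant and restricts to the Maurer--Cartan form of $B$ on each fibre.}

In a local trivialization the fibre coordinate equals $\exp(z''+\int\eta)$, where $\int\eta$ is an Abelian integral on the base. The theorem applies again to $X'$. So {\em every single-valued inversion is performed in at most $n$ steps, each of which substitutes Abelian integrals into Abelian functions.} In particular, the inverse exists outside a finite union of locally closed analytic sets of positive codimension.

The proof depends on a study of ordinary differential equations. A {\em trajectory} of a system, uniform or not, is a meromorphic map $f$ from a plane domain to $X$ which meets $X^0$ and satisfies
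$$f^*\omega=v\,dt,\qquad v\in\C^n\setminus\{0\}.$$
The vector fields dual to the $\omega_i$ commute, so trajectories are the solutions of algebraic differential equations which are integrable by commuting symmetries. Examples are the solutions of any Hamiltonian system with a complete set of rational integrals in involution, through the points where these integrals have independent differentials.

\statement{Theorem 3}{Let $f$ be a trajectory meromorphic in $\C$, and let $K=\C(f)$ be the field generated by its coordinates. There are fields $\C=K_0\subset\dots\subset K_m=K$, $m\le n$, such that $K_j$ is a finite extension of $\C(\exp\Psi_j)$. Here $\Psi_j$ is an entire map to the Lie algebra of a commutative algebraic group, and the components of $\Psi_j'$ belong to $K_{j-1}$. If $K(t)$ has transcendence degree $d\ge1$ over $\C(t)$, then each $y\in K$ satisfies, with some $c$,
\begin{equation}\label{Hay}
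T(r,y)\le\exp_{d-1}(r^c),\qquad r>r_0.
\end{equation}}

Here $\exp_k$ is the $k$-th iterate of the exponential. Hayman's conjecture \cite{H2} asserts (\ref{Hay}) for meromorphic solutions of all algebraic differential equations of order $d$; see \cite{NWu} for earlier cases. Theorem 3 confirms it for integrable equations of every order. It says nothing about non-integrable ones, and we do not decide whether the finite extensions can be removed.

\statement{Theorem 4}{Let $f$ be a trajectory in a bounded simply connected domain $D$, and let $\kappa$ map the unit disk conformally onto $D$. If $f$ meets $X^0$, then for almost every $s$ the point $f(\kappa(re^{is}))$ has a limit in $X^0$ as $r\to1$. Consequently $f$ continues analytically through almost every boundary point.}

Our method is to place $X$ in a commutative algebraic group and to show that the image has a stabilizer of positive dimension. At an isolated singularity this is done by the argument of Bloch \cite{Bl}. Boundary arcs are excluded by comparing Nevanlinna theory in the disk with a polynomial bound for area. The idea of bounding volume by counting definable pieces comes from work on the Ax--Lindemann theorem, for example \cite{UY}. Finally, a theorem on closures of definable sets shows that no other boundaries need to be considered.

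\section{Preliminaries}

We write groups additively, and refer to \cite{Br} for their structure. A connected commutative algebraic group $G$ has a largest connected linear subgroup $U\times M$, where $U$ is a vector group and $M\cong(\C^*)^b$. The quotient $A=G/(U\times M)$ is an Abelian variety, and $S=G/U$ is semi-Abelian. A connected algebraic subgroup with finitely many torsion points lies in $U$.

Lie algebras are denoted by Gothic letters. We write $\sigma$ for the projection $G\to S$ and for its differential, $\theta$ for the $\mathfrak g$-valued Maurer--Cartan form, and $\Lambda$ for the kernel of $\exp$. For a subvariety $Z\subset G$, let $\St(Z)$ be the identity component of its stabilizer.

The next two results are essentially known; compare \cite{FW} and \cite{Bl,NW}. The precise versions that we need are proved in the Appendix.

\statement{Theorem B}{Let $\omega$ be a closed regular $\C^n$-valued $1$-form on a smooth irreducible affine variety $X^0$. There are a group $G$, a morphism $\alpha:X^0\to G$ and a linear map $\lambda:\mathfrak g\to\C^n$ such that:
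\newline a) $\omega=\alpha^*(\lambda\theta)$;
\newline b) the group of periods of $\alpha^*\theta$ is $\Lambda$;
\newline c) $\ker\lambda$ contains the Lie algebra of no algebraic subgroup of positive dimension.}

\statement{Theorem C}{Let $g$ be a holomorphic map of a plane domain to $G$, let $g^*\theta=\xi\,dt$, and let $Z$ be the Zariski closure of the image.
\newline a) If a rational function $R$ on $Z$ is $\St(Z)$-invariant, then $R\circ g$ is algebraic over the field generated by the components of $\xi,\xi',\xi'',\dots$.
\newline b) There are finitely many rational functions $R_i$ on $S$, including the coordinates of an affine chart which meets $\sigma\circ g$, such that $h_i=R_i\circ\sigma\circ g$ are meromorphic, not identically zero, and
$$|\sigma\xi|\le C\sum|h_i'/h_i|.$$
If the domain is the unit disk and $g=\exp\psi$, then also
$$\int_0^{2\pi}|\sigma\psi(re^{is})|^{1/2}ds\le C\Bigl(1+\sum T(r,h_i)\Bigr).$$}

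The word {\em definable} refers to the o-minimal structure $\R_{\rm an,exp}$, generated by restricted analytic functions and the real exponential. Part a) below is from \cite{DM}. Part b) is \cite[Theorem 1.4]{DS}, which extends the theorem of Peterzil and Starchenko \cite{PS} for lattices.

\statement{Theorem D}{a) A definable set is a finite union of real analytic submanifolds. In a definable family of sets, the number of connected components is bounded.
\newline b) Let $N\subset\R^k$ be closed and definable, and let $\Gamma\subset\R^k$ be a discrete subgroup. The set of all finite limits of sequences $x_j+\gamma_j$, where $x_j\in N$, $|x_j|\to\infty$ and $\gamma_j\in\Gamma$, is a finite union of sets $C_i+V_i+\Gamma$, with definable sets $C_i$ and real linear subspaces $V_i$.}

We also use Nevanlinna theory \cite{H1}, in the disk and near an isolated singularity, and classical facts on Hardy spaces \cite{Du}.

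\section{Proofs of Theorems 3 and 4}

Given a system, choose an affine $X^0$ and take $G,\alpha,\lambda$ from Theorem B. By c), $\lambda$ is injective on $\mathfrak u=\ker\sigma$. Hence
\begin{equation}\label{lin}
\mbox{$u\in\mathfrak g$ is a linear function of the pair $(\lambda u,\sigma u)$.}
\end{equation}
Let $Y$ be the Zariski closure of $\alpha(X^0)$. It has dimension $n$, and $(Y,\lambda\theta)$ is a system. Let $Y^*$ be the set of smooth points $y\in Y$ where $\lambda$ maps $T_yY\subset\mathfrak g$ isomorphically onto $\C^n$. For $y\in Y^*$, let $\xi_v(y)\in T_yY$ be the vector with $\lambda\xi_v(y)=v$.

Put $B=\St(Y)$. The set $Y^*$ and the regular map $\xi_v:Y^*\to\mathfrak g$ are $B$-invariant. As $\mathfrak b\subset T_yY$, the map $\lambda$ is injective on $\mathfrak b$. So $\lambda\theta$ modulo $\lambda\mathfrak b$ defines a system on $Y/B$, non-degenerate on $Y^*/B$. We call it the {\em quotient system}.

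In the following lemmas, $g$ is a holomorphic map to $G$ with $g^*\theta=\xi\,dt$ and $\lambda\xi=v$.

\statement{Lemma 1}{If $g$ is defined in a punctured neighborhood of $0$, and $\sigma\circ g$ is meromorphic at $0$, then $g$ extends holomorphically to $0$, with $g(0)\in G$.}

{\em Proof.} The projection of $g$ to $A$ extends to $0$. In a local trivialization of $S\to A$ the fibre coordinates of $\sigma\circ g$ are meromorphic. Their orders at $0$ define an algebraic homomorphism $\C^*\to M$, with generator $\nu\in\mathfrak m$. We have $\exp(2\pi i\nu)=0$, and $\sigma\xi-\sigma\nu/t$ is holomorphic. By (\ref{lin}), $\xi-\mu/t$ is holomorphic for some $\mu\in\mathfrak g$ with $\sigma\mu=\sigma\nu$ and $\lambda\mu=0$.

Since $g$ is single-valued, $\exp(2\pi i\mu)=0$. But $\mu-\nu\in\mathfrak u$, and $\exp$ is injective on $\mathfrak u$, so $\mu=\nu$. Thus $\lambda\nu=0$, and Theorem B, c) gives $\nu=0$. So $\xi$ is holomorphic at $0$, as required.

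\statement{Lemma 2}{Let $g$ be defined in a domain $\Omega$, and suppose that the Zariski closure $Z$ of its image has $\St(Z)\subset U$.
\newline a) $g$ extends holomorphically to every finite isolated point of $\partial\Omega$.
\newline b) If $\Omega=\C$, then $\xi$ takes values in $\mathfrak u$.
\newline c) If $\kappa$ is a bounded conformal map of the unit disk into $\Omega$, and $g\circ\kappa=\exp\psi$, then
$$\int_0^{2\pi}|\psi(re^{is})|^{1/2}ds\le C\log\frac e{1-r}.$$}

{\em Proof.} In case a), send the point to infinity by a M\"obius change of variable. Then in both a) and b) the map is defined near infinity, and $\lambda\xi$ is bounded there. Take $h_i$ from Theorem C, b), and put $T(r)=\sum T(r,h_i)$. The components of $\xi$ are holomorphic. By (\ref{lin}) and the lemma on the logarithmic derivative, they and their derivatives have characteristic $O(\log r+\log^+T(r))$ outside a set of finite measure.

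The functions $R_i\circ\sigma$ are $U$-invariant. By Theorem C, a), the $h_i$ are therefore algebraic over these components and derivatives. Hence
$$T(r)=O(\log r+\log^+T(r))$$
outside the exceptional set. So the $h_i$, and with them $\sigma\circ g$, are meromorphic at infinity. Now a) follows from Lemma 1. In case b), $\sigma\circ g$ is a morphism from $\C$ to a semi-Abelian variety, so it is constant.

For c), apply the same argument to $g\circ\kappa$. Now $\lambda\psi'=\kappa'v=O(1/(1-r))$, and we obtain $T(r)=O(\log(e/(1-r)))$ outside a set on which $\int dr/(1-r)<\infty$. Monotonicity of $T$ removes this set. Since $\lambda\psi$ is bounded, c) follows from (\ref{lin}) and Theorem C, b).

\statement{Lemma 3}{Suppose that $g$ takes values in $Y$ and meets $Y^*$. With $\kappa$ and $\psi$ as above,
$$\iint_{|\psi|\le\rho}|\psi'|^2\,dx\,dy\le C\rho^{2\dim G},\qquad\rho\ge1.$$}

{\em Proof.} We have $\lambda\psi=c+\kappa v$ with a constant $c$, so $\psi$ is injective. Its image lies in the analytic set
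\begin{equation}\label{curve}
\{u\in\mathfrak g:\ \exp u\in Y,\ \lambda u\in c+\C v\}.
\end{equation}
If $\exp\psi(\zeta)\in Y^*$, which holds for all but countably many $\zeta$, then near $\psi(\zeta)$ this set coincides with the image of a neighborhood of $\zeta$.

Fix linear coordinates on $\mathfrak g$. The sets
$$\{w\in\mathfrak g:\ |w|<1,\ \ p+\exp w\in Y,\ \ \lambda w\in q+\C v,\ \ w_j=a\},$$
with parameters $p\in G$, $q\in\C^n$, $a\in\C$, form a definable family. By Theorem D, a), each has at most $C_0$ isolated points. Therefore, on the $\psi$-preimage of any unit ball, a non-constant coordinate $\psi_j$ takes almost every value at most $C_0$ times. These values lie in a unit disk, so the integral of $|\psi_j'|^2$ over this preimage is at most $\pi C_0$. It remains to cover the ball of radius $\rho$ by $O(\rho^{2\dim G})$ unit balls.

\medskip

In proving the two theorems we may assume that $f$ is Zariski dense. Indeed, the $\omega_i$ span the cotangent space at a generic point of the Zariski closure of $f$, so some of them form a system on this closure. We choose the new affine $X^0$ inside the old one. By Lemma 1, $g=\alpha\circ f$ is holomorphic with values in $G$. We write $g=\exp\Psi$, so that
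\begin{equation}\label{quad}
\Psi'=\xi_v\circ g=\xi_v\circ f_1,
\end{equation}
where $f_1$ is $g$ modulo $B$. Either $Y/B$ is a point and $\Psi'$ is constant, or $f_1$ is a Zariski dense trajectory of the quotient system. Both proofs go by induction on $n$.

\medskip

{\em Proof of Theorem 3.} We have $B\ne0$. For otherwise Lemma 2, b) and (\ref{lin}) would show that $\Psi'$ is a non-zero constant in $\mathfrak u$, and $Y$ would be a coset of a one-dimensional subgroup. Now $K$ is a finite extension of $\C(\exp\Psi)$, and by (\ref{quad}) the components of $\Psi'$ lie in $\C(f_1)$. The induction hypothesis for $f_1$ gives the chain of fields.

Let $d_j$ be the transcendence degree of $K_j(t)$ over $\C(t)$. If $d_j=0$, then $K_j\subset\C(t)$. For $d_j\ge1$ we prove (\ref{Hay}) in $K_j$, with $d=d_j$, by induction on $j$. If $d_j=d_{j-1}$, then $K_j$ is algebraic over $K_{j-1}(t)$, and the estimate persists. If $d_j>d_{j-1}$, the information on the entire map $\Psi_j'$ gives
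$$\max_{|t|\le r}|\Psi_j(t)|\le\exp_{d_{j-1}}(r^c)$$
for some $c$ and all large $r$. In a suitable projective embedding, the exponential map of a commutative algebraic group is given by entire functions of order at most two without common zeros \cite{Se}. So the characteristic of each element of $K_j$ is at most $\exp_{d_{j-1}}(r^{c'})$ for large $r$, which suffices.

\medskip

{\em Proof of Theorem 4.} We first show that $\psi=\Psi\circ\kappa$ has finite radial limits almost everywhere.

\medskip

{\em Case 1.} $B\ne0$. If $\Psi'$ is constant, the claim is Fatou's theorem for $\kappa$. Otherwise, by induction, $f_1\circ\kappa$ tends to a point of $Y^*/B$ along almost every radius. So $f_1$ continues analytically to the end of the corresponding path. As $\xi_v$ is regular on $Y^*/B$, (\ref{quad}) shows that $\Psi$ continues too.

\medskip

{\em Case 2.} $B=0$. Put $r_k=1-2^{-k}$, $k\ge1$. Lemma 2, c) and the Hardy--Littlewood maximal theorem for $H^{1/2}$ give
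$$\int_0^{2\pi}\max_{r\le r_{k+1}}|\psi(re^{is})|^{1/2}ds\le Ck.$$
Let $E_k$ be the set of $s$ such that $|\psi(re^{is})|\le k^6$ for all $r\le r_{k+1}$. Its complement has measure at most $Ck^{-2}$. Thus almost every $s$ belongs to $E_k$ for all large $k$. By Lemma 3 and the Schwarz inequality,
$$\int_{E_k}\int_{r_k}^{r_{k+1}}|\psi'(re^{is})|\,dr\,ds\le C\,2^{-k/2}k^{6\dim G}.$$
The right-hand side is summable, so almost every radius has a $\psi$-image of finite length. This proves the claim.

\medskip

Choose a non-empty Zariski open $Y^0\subset Y^*$ over which $\alpha$ is a finite unramified covering. The image of $\psi$, and hence every finite radial limit, lies in a one-dimensional irreducible component of the set (\ref{curve}). Only countably many points $u$ of this component have $\exp u\notin Y^0$. Since $\lambda\psi=c+\kappa v$, the uniqueness theorem of F. and M. Riesz shows that these points are radial limits only on a set of measure zero. So along almost every radius $g\circ\kappa$ tends to a point of $Y^0$, and its lift $f\circ\kappa$ tends to a point of $X^0$.

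\section{Proofs of Theorems 1 and 2}

Let $(X,\omega)$ be uniform. We keep the notation of Section 3, with $X^0$ as in the definition of uniformity. By Theorem B, the group of periods of $\omega$ is $\Gamma=\lambda\Lambda$. It is discrete: a loop with a small period $\gamma\ne0$, followed by a short path with integral $-\gamma$, would be a non-closed path with integral zero.

Define a holomorphic homomorphism
$$\pi:G\to\C^n/\Gamma,\qquad\pi(\exp u)=\lambda u+\Gamma.$$
Uniformity says that $\pi\circ\alpha$ is injective. So $\alpha$ is birational onto $Y$. The restriction of $\pi$ to $Y^*$ is locally biholomorphic and injective on a dense open set, hence injective. Let $\mathcal D\subset\C^n$ be the preimage of $\pi(Y^*)$, and let $F:\mathcal D\to Y^*$ be the map with $\pi(F(z))=z+\Gamma$.

The next two lemmas use only property c) of Theorem B and the existence of a homomorphism $\pi$, with differential $\lambda$, which is injective on $Y^*\neq\emptyset$.

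\statement{Lemma 4}{The boundary $\partial\mathcal D$ is a countable union of real analytic submanifolds of dimension less than $2n$.}

{\em Proof.} Write $\mathfrak g=\R\Lambda\oplus\mathfrak n$, where $\mathfrak n$ is the real Lie algebra of $U\times(\R_{>0})^b\subset U\times M$. Let $\mathcal F$ be the sum of $\mathfrak n$ and a closed fundamental parallelotope of $\Lambda$ in $\R\Lambda$. The map $\exp:\mathcal F\to G$ is surjective, proper and definable. So
$$N=\lambda\bigl(\{u\in\mathcal F:\exp u\in Y^*\}\bigr)$$
is definable, and $\mathcal D=N+\Gamma$. Let $N_\infty$ be the set of limits in Theorem D, b) for $\overline N$. In its definition one may take $x_j\in N$. Since $\Gamma$ is discrete, $\overline{\mathcal D}=(\overline N+\Gamma)\cup N_\infty$.

Suppose that $x_j=\lambda u_j\in N$, with $u_j$ as in the definition of $N$, and that $x_j+\gamma_j\to z\in\mathcal D$. Then $\exp u_j=F(x_j+\gamma_j)\to F(z)\in Y^*$. By properness, a subsequence of $x_j$ converges to a point of $N$. It follows that $\mathcal D$ meets neither $N_\infty$ nor $\overline N\setminus N$. Therefore
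$$\partial\mathcal D=\bigl((\overline N\setminus N)+\Gamma\bigr)\cup N_\infty.$$
Now apply Theorem D, and note that $\partial\mathcal D$ has no interior.

\statement{Lemma 5}{If $n\ge1$, then $B\ne0$.}

{\em Proof.} Suppose that the stabilizer $\Sigma$ of $Y$ is finite, and fix $v\ne0$. The sets $Y\cap(Y-\tau)$, for torsion points $\tau\notin\Sigma$, are countably many proper subvarieties of $Y$. The set $\{y\in Y^*:\xi_v(y)\in\mathfrak u\}$ is also a proper subvariety, for otherwise $\xi_v$ would be constant by (\ref{lin}), and would belong to $\mathfrak b$.

Choose $z_0\in\mathcal D$ with $F(z_0)$ outside all these sets. By Sard's theorem we may also arrange that the image of $z_0$ in $\C^n/\C v$ is a regular value for the projection of each manifold of Lemma 4. Then
$$E=\{t\in\C:z_0+tv\in\partial\mathcal D\}$$
is a countable union of points and open real analytic arcs.

Let $\Omega_0$ be the component of $\{t:z_0+tv\in\mathcal D\}$ which contains $0$. Put $g(t)=F(z_0+tv)$, and let $Z$ be the Zariski closure of $g(\Omega_0)$. A torsion point $\tau$ of $\St(Z)$ satisfies $F(z_0)+\tau\in Y$, so it belongs to $\Sigma$. Hence $\St(Z)\subset U$, and Lemma 2 applies. In particular, $g$ extends to the domain $\Omega$ obtained by adding to $\Omega_0$ its isolated boundary points. We have $\partial\Omega\subset E$, where the boundary is taken in $\C$.

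\medskip

{\em Case 1.} $\partial\Omega$ is empty. Then Lemma 2, b) gives $\xi_v(F(z_0))\in\mathfrak u$, against the choice of $z_0$.

\medskip

{\em Case 2.} $\partial\Omega$ has an isolated point $p$. By Lemma 2, a), $g$ is holomorphic at $p$. So it takes values in $Y^*$ in a punctured neighborhood of $p$. Since $\pi(g(t))=z_0+tv+\Gamma$, this punctured neighborhood lies in $\Omega_0$. Then $p\in\Omega$, a contradiction.

\medskip

{\em Case 3.} $\partial\Omega$ is non-empty and perfect. Write each arc of $E$ as a countable union of compact arcs. By Baire's theorem there is a point $p\in\partial\Omega$ near which $\partial\Omega$ is contained in a single analytic arc $\ell\subset E$. This arc cuts a small disk about $p$ into two Jordan domains. They do not meet $\partial\Omega$, so one of them is contained in $\Omega$.

Apply Theorem 4 in this Jordan domain, to the system $(Y,\lambda\theta)$ and the open set $Y^*$. We find a path ending at a point $t_1\in\ell$ along which $g$ tends to some $y\in Y^*$. Then $\pi(y)=z_0+t_1v+\Gamma$, so $z_0+t_1v\in\mathcal D$. This contradicts $t_1\in E$, and the lemma is proved.

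\medskip

{\em Proof of Theorem 2.} The variety $X$ is birational to $Y^*$, and $Y^*\to Y^*/B$ is a principal bundle. By Lemma 5, $\dim B>0$. Choose a decomposition $\C^n=\C^{n'}\oplus\lambda\mathfrak b$, and identify $\lambda\mathfrak b$ with $\mathfrak b$. The components $\omega',\omega''$ of $\lambda\theta$ have the required form, with $\omega'$ coming from the quotient system.

To see that this system is uniform, take a path in $Y^*/B$ with $\int\omega'=0$, and lift it to $Y^*$. Adding a path in the last fibre, we can make $\int\omega''=0$ as well. Then $\pi$ takes the same value at the two ends. They coincide, so the original path is closed.

\medskip

{\em Remark.} The set $\mathcal D$ is the product of $\lambda\mathfrak b$ and the corresponding set for $Y^*/B$. Shrinking a Zariski open set removes from the domain of the inverse only a proper analytic subset. By induction, this proves the assertion about the domain made after Theorem 2.

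\statement{Lemma 6}{Let $G$ be any connected commutative algebraic group, and let $Y\subset G$ be a closed subvariety containing $0$. Suppose that a holomorphic homomorphism $\pi:G\to\C^n/\Gamma$, with differential $\lambda$, maps $Y$ biholomorphically onto $\C^n/\Gamma$. Then there are a group $H$ with $\mathfrak h=\C^n$, a triangular map $\phi$, and an isomorphism of varieties $J:H\to Y$ such that $J(0)=0$ and
$$J^*(\lambda\theta)=\theta_H-d\phi.$$}

{\em Proof.} We use induction on $n$, the case $n=0$ being trivial. First divide $G$ by the largest connected algebraic subgroup of $\ker\pi$. The image of $Y$ is again a holomorphic section over $\C^n/\Gamma$. So it is a smooth closed subvariety, and $Y$ maps onto it isomorphically. We may thus assume property c) of Theorem B. Then $B=\St(Y)\ne0$ by Lemma 5.

As $B\subset Y$, the subgroup $\pi(B)$ is closed, and $Y/B\subset G/B$ maps biholomorphically onto $(\C^n/\Gamma)/\pi(B)$. By induction we obtain $H'$, $\phi'$ and $J':H'\to Y/B$.

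Let $U'$ be the largest vector subgroup of $G/B$; it is the image of $U$. A morphism from a connected algebraic group to a semi-Abelian variety which preserves $0$ is a homomorphism. Hence
$$J'(x+x')-J'(x)-J'(x')$$
is a regular symmetric cocycle with values in $U'$. Like every regular function, it factors through the largest linear quotient $L$ of $H'$, in each variable. It defines a commutative extension of $L$ by $U'$. This extension splits, since connected commutative linear groups are products of vector groups and tori. So the cocycle is a coboundary. Lifting from $U'$ to $U$, we get
$$J'=\iota+\chi\pmod B,$$
where $\iota:H'\to G/B$ is a homomorphism, $\chi:H'\to U$ is regular, and $\chi(0)=0$. Put
$$H=\{(p,x)\in G\times H':p+B=\iota(x)\},\qquad J(p,x)=p+\chi(x).$$
Then $H$ is an extension of $H'$ by $B$, and $J$ is an isomorphism of varieties onto $Y$.

The form $J^*(\lambda\theta)$ is the sum of an invariant form and $d(\lambda\chi)$. Decompose $\C^n=\C^{n'}\oplus\lambda\mathfrak b$. The first component of this form is the pull-back of $\theta_{H'}-d\phi'$. The second is $\eta-d\phi''$, where $\phi''$ is regular on $H'$, and $\eta$ is invariant and equals $\lambda$ on $\mathfrak b$. The invariant form $(\theta_{H'},\eta)$ identifies $\mathfrak h$ with $\C^n$. The map $\phi=(\phi',\phi'')$ is triangular for the chain formed by the preimages of the subgroups $H_j'$, followed by $0$. The lemma follows.

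\medskip

{\em Proof of Theorem 1.} If $F$ is given by (\ref{F}), then $F^*(\theta_H-d\phi)=dz$. So the derivatives of rational functions of $F$ are rational functions of $F$. Since the Jacobian is not zero, the $R_i$ form a transcendence basis of $\C(H)$, and (\ref{BB}) follows.

Conversely, assume (\ref{BB}). The $y_i$ are algebraically independent. Together with their first derivatives they generate a finite extension $\C(X)$ of $\C(y_1,\dots,y_n)$. This field is preserved by the independent commuting derivations $\partial/\partial z_j$. The dual forms are closed, so we have a system $(X,\omega)$ and a meromorphic map $F$ from $\C^n$ to $X$ with $F^*\omega=dz$. Continuation of a local inverse of $\int\omega$ along paths in $X^0$, starting from a germ of $F$, gives only germs of $F$. Hence the system is uniform, and we may replace $X$ by $Y$.

Lemma 1 applies to the restriction of $F$ to every line not contained in a fixed proper analytic set. So the meromorphic form $F^*\theta$ has no poles on such lines, and therefore has no poles at all. After a translation of $Y$ we have $F=\exp\Psi$, where $\Psi$ is entire, $\Psi(0)=0$ and $\lambda\Psi(z)=z$.

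Since $\pi$ is injective on $Y^*$, the map $F$ is $\Gamma$-periodic, and defines a holomorphic section of $\pi$. Its image is a closed $n$-dimensional submanifold of $G$ contained in the irreducible variety $Y$, so it equals $Y$. Now apply Lemma 6, and normalize $\phi(0)=0$. The map $F_1=J^{-1}\circ F$ satisfies
$$F_1^*\theta_H=dz+d(\phi\circ F_1),\qquad F_1(0)=0.$$
This is (\ref{F}), and the $y_i$ are rational functions of $F_1$.

\section{Appendix}

{\em Proof of Theorem B.} The quasi-Albanese map $X^0\to S_0$ induces an isomorphism of first integral homology modulo torsion \cite{NW}. Let $A_0$ be the Abelian quotient of $S_0$, and let $G_0\to S_0$ be the pull-back of the universal vector extension of $A_0$. Invariant forms on that extension represent all classes in $H^1(A_0,\C)$. Invariant forms on $S_0$ restrict to all classes of its torus. So invariant forms on $G_0$ represent all of $H^1(G_0,\C)=H^1(S_0,\C)$.

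As $X^0$ is affine, the quasi-Albanese map lifts to a morphism $\alpha_0:X^0\to G_0$. For a suitable linear map $\lambda_0$, the form $\omega-\alpha_0^*(\lambda_0\theta)$ has no periods. By Grothendieck's comparison theorem \cite{Gr} it equals $dh$ with a regular $h:X^0\to\C^n$. The group $G_0\times\C^n$ and the map $(\alpha_0,h)$ satisfy a) and b). To obtain c), divide by the largest connected algebraic subgroup whose Lie algebra lies in $\ker\lambda$. The quotient map is surjective on fundamental groups, so b) persists.

\medskip

{\em Proof of Theorem C.} a) Let $k$ be the field generated by the components of $\xi,\xi',\dots$, and let $K=k(g)$. Both fields are preserved by $\partial=d/dt$. The map $\delta\mapsto\theta(\delta)$ embeds the space of derivations of $K$ over $k$ into $\mathfrak g\otimes K$. Let $V$ be its image. The commutator $[\partial,\delta]$ is again such a derivation. Since $d\theta=0$ and $\delta\xi=0$,
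$$\theta([\partial,\delta])=\partial\,\theta(\delta).$$
Thus $V$ is preserved by $\partial$.

Take the basis of $V$ in reduced echelon form. The derivatives of its vectors lie in $V$ and have zeros in all pivot positions, so they vanish. Hence $V$ has a basis of constant vectors. The corresponding invariant vector fields are tangent to $Z$, so they belong to the Lie algebra of $\St(Z)$. Therefore every derivation of $K$ over $k$ annihilates $R\circ g$, which is then algebraic over $k$.

b) Fix a point $t_0$ of the domain. Cover $A$ by finitely many affine open sets $A_k$, each containing the projection of $g(t_0)$, with two properties. The bundle $S\to A$ is trivial over $A_k$, with fibre coordinates $w_{kj}$. There are regular functions $a_{kl}$ without zeros on $A_k$ whose differentials form a basis at each point. Suitable translates of one such set will do. Choose compact sets $Q_k\subset A_k$ which cover $A$.

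For the $R_i$ take all $w_{kj}$ and $a_{kl}$, together with affine coordinates on the part of $S$ over $A_1$ which do not vanish at $\sigma(g(t_0))$. Over $Q_k$, an invariant form on $S$ is a combination of the $dw_{kj}/w_{kj}$ and $da_{kl}/a_{kl}$ with bounded coefficients. This gives the first inequality.

For the second, put $T(r)=1+\sum T(r,h_i)$, and let $\psi_A$ be the projection of $\psi$ to the Lie algebra of $A$. The coordinates $a_{kl}$ show that $|\psi_A'|^2$ is at most a constant times the sum of the squared spherical derivatives of the $h_i$. Green's formula and the Ahlfors--Shimizu form of the characteristic then give
$$\int_0^{2\pi}|\psi_A(re^{is})|^2ds\le CT(r).$$

The quotient of $S$ by its maximal compact subgroup is $\R^b$. The components of the quotient map can be taken equal to $\log|w_{kj}|+O(1)$ over $Q_k$. Composed with $\exp$, they are the real parts of complex linear forms $l_j$ on $\mathfrak s$, which restrict to coordinates on $\mathfrak m$. By the first main theorem,
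$$\int_0^{2\pi}|\mathrm{Re}\,l_j(\sigma\psi(re^{is}))|\,ds\le CT(r).$$
Kolmogorov's theorem on conjugate functions now bounds the integral of $|l_j(\sigma\psi)|^{1/2}$ by $CT(r)$. Since $\sigma\psi$ is a linear function of $\psi_A$ and the $l_j(\sigma\psi)$, the second inequality follows.

\end{document}
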